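\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\bB}{\beta_{\mathrm{BBM}}}
\newcommand{\bs}{\beta_{*}}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KL}{\operatorname{KL}}

\title{\textsc{\Large The Exact Exponential Rate of the Convergence Time to Equilibrium of the Spherical $p$-Spin Glass}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
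\maketitle

\begin{abstract}
We compute the exponential rate of the inverse spectral gap of the Langevin dynamics of the spherical pure $p$-spin glass, for every $p\geq3$ and every inverse temperature below an explicit value $\bs$. The rate vanishes up to the Barrat--Burioni--M\'ezard point $\bB<\bs$. Beyond that point it is positive, and it equals the depth of the free energy well around the ground state. The proof differentiates the gap in the temperature and determines the possible energies of all approximately stationary measures.
\end{abstract}

\section{Introduction and Main Result}

The spherical pure $p$-spin model \cite{CS92} is a mean field spin glass whose energy, unlike that of the Random Energy Model (REM) and of its generalization (GREM), varies continuously with the configuration. Fix an integer $p\geq3$. Let $\Sp$ be the unit sphere of $\R^N$ and $d\s$ its uniform probability measure. Given independent standard Gaussian variables $J_{i_1\cdots i_p}$, set
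\[
H(m)=\frac1{\sqrt N}\sum_{i_1,\ldots,i_p=1}^NJ_{i_1\cdots i_p}\,m_{i_1}\cdots m_{i_p},\qquad m\in\R^N.
\]
The Gibbs measure at inverse temperature $\beta$ is
\[
\pi(d\s)=\pi_{\beta}(d\s)=Z_N(\beta)^{-1}e^{N\beta H(\s)}\,d\s .
\]
By \cite{ABC,Sub17a} and Gaussian concentration, there is an explicit constant $E_0$ such that
\begin{equation}\label{GS}
\lim_{N\to\infty}\max_{\Sp}H=E_0>E_\infty:=2\sqrt{(p-1)/p}\qquad\text{a.s.}
\end{equation}

\paragraph{The TAP free energy.}
For $0\le q<1$ and $|m|<1$, let
\begin{gather*}
T(q)=\tfrac12\log(1-q)+\tfrac{\beta^2}2\big(1-q^p-pq^{p-1}(1-q)\big),\\
F(m)=\beta H(m)+T(|m|^2),\qquad f(q)=\beta E_0q^{p/2}+T(q).
\end{gather*}
Then $F$ is the Thouless--Anderson--Palmer (TAP) free energy \cite{CS95}, and $f$ is its limiting profile along the ray through a ground state. Put
\begin{equation}\label{wa}
w(q)=\beta\sqrt{p(p-1)}\,q^{p/2-1}(1-q),\qquad a(q)=-2T'(q)=\frac{1+w(q)^2}{1-q}.
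\end{equation}
The function $w$ increases and then decreases, and its maximum is $\beta/\bs$, where
\[
\bs=\frac{p^{(p-1)/2}}{2\sqrt{p-1}\,(p-2)^{(p-2)/2}}.
\]
Let $z\in(0,1)$ solve $z+z^{-1}=2E_0/E_\infty$, and set $\bB=z\bs$. A direct computation gives
\begin{equation}\label{fprime}
2(1-q)f'(q)=\big(w(q)-z\big)\big(z^{-1}-w(q)\big).
\end{equation}
Thus $f'<0$ when $\beta<\bB$. When $\bB\le\beta<\bs$, we have $f'\geq0$ exactly on $[q_-,q_+]$, where $q_-\le q_+$ are the solutions of $w(q)=z$. The depth of the resulting well is
\[
D(\beta)=\begin{cases}0,&0<\beta\le\bB,\\ f(q_+)-f(q_-),&\bB<\beta<\bs.\end{cases}
\]

\paragraph{Dynamics.}
The Langevin dynamics is the diffusion on $\Sp$ with generator $L=N^{-1}\Delta+\beta\nabla H\cdot\nabla$. This is the usual dynamics on the sphere of radius $\sqrt N$, rescaled in space. It is reversible for $\pi$, and its spectral gap is
\[
\lambda_N(\beta)=\inf_{u}\frac{N^{-1}\int|\nabla u|^2\,d\pi}{\operatorname{Var}_\pi(u)} .
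\]

For the Metropolis dynamics of the REM, Fontes, Isopi, Kohayakawa and Picco \cite{FIKP} showed that $-N^{-1}\log\lambda_N$ converges to $\beta\sqrt{2\log2}$. Nascimento and Fontes \cite{NF} bounded this quantity from above for the GREM. Both papers use canonical paths that avoid unfavorable configurations, and such paths exist because the energies have a great deal of independence.

For $p$-spin interactions, the known results distinguish fast from slow regimes. In the present model, Gheissari and Jagannath \cite{GJ} proved that the gap is of order one for small $\beta$ and exponentially small for large $\beta$. Further bounds for spherical and Ising models are in \cite{BJ18,Bad,KW}, and for the Sherrington--Kirkpatrick model in \cite{OAI,Sel}. Barrat, Burioni and M\'ezard \cite{BBM} predicted that metastable states appear at $\bB$. Ben Arous and Jagannath \cite{BJ24} proved that such states exist beyond this point, and asked for the sharp boundary of slow mixing. For $\beta<\bs$ one can sample from $\pi$ by stochastic localization \cite{HMP} or by simulated annealing \cite{HMRW}, but these results give no control of the gap, which is sensitive to exponentially rare traps.

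Our main result locates the boundary and gives the rate on both sides of it.

\begin{teo}\label{main}
For every $p\geq3$ and every $0<\beta<\bs$,
\[
\lim_{N\to\infty}-\frac1N\log\lambda_N(\beta)=D(\beta)\qquad\text{a.s.}
\]
\end{teo}

We make four comments.
\begin{enumerate}
\item The relaxation time is subexponential for $\beta\le\bB$ and exponential for $\bB<\beta<\bs$. By \eqref{fprime}, $D(\beta)\sim c_p(\beta-\bB)^{3/2}$ as $\beta\downarrow\bB$. The free energy equals $\beta^2/2$ on all of $(0,\bs)$ and shows no sign of this transition. For $p=3$, $\bB\approx0.894$ and $\bs\approx1.061$. As $p\to\infty$, $\bB\to0$ and $\bs\to e/2$. To our knowledge, a nonzero rate had not been determined before for any $p$-spin glass.

\item The time to reach equilibrium from the worst starting point is also $e^{ND(\beta)+o(N)}$. Indeed, on the sphere of radius $\sqrt N$ the Bakry--\'Emery curvature is bounded below, by Lemma \ref{hess}(a). Wang's Harnack inequality \cite{Wang} then bounds the $L^2\to L^\infty$ norm of $e^L$ by $e^{CN}$. Hence, for $t\geq1$,
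\[
\tfrac12e^{-\lambda_Nt}\le\sup_\s\|e^{tL}(\s,\cdot)-\pi\|_{\mathrm{TV}}\le e^{CN}e^{-\lambda_N(t-1)}.
\]

\item We do not treat $\beta\geq\bs$, where Plefka's condition $w<1$ fails for some $q$. For $\beta\le\bB$ we prove a subexponential bound, not a polynomial one.

\item The lower bound on the relaxation time follows the method of Subag \cite{Sub17b} and of \cite{BJ24}, and amounts to computing a Franz--Parisi potential \cite{FP}. The new part is the upper bound, which borrows the following ideas. The gradient of a slow eigenfunction concentrates at saddles, as in the semiclassical theory of the Witten Laplacian \cite{HS}. We observe the system through the Gaussian channel of stochastic localization \cite{Eld,EM}. The inverse TAP Hessian serves as a covariance, as in \cite{HMP,JSS}. Uniform control of the Hessian spectrum goes back to \cite{Sub21}, and Lemma \ref{pin} is a weak regularity lemma in the manner of \cite{FK}.
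\end{enumerate}

In Section \ref{sec2} we express the derivative of the gap in $\beta$ as a difference of two energies, and reduce Theorem \ref{main} to two propositions. The first is proved in Section \ref{sec3}, in five steps. The second has a short proof, given in Section \ref{sec4}. The appendix contains auxiliary lemmas and the results that we quote.

\section{Proof of Theorem \ref{main} -- Differentiating the gap}\label{sec2}

In this section and the next, the disorder is fixed. We assume that it satisfies \eqref{GS}, the conclusions of Lemma \ref{hess}, and
\begin{equation}\label{RS}
N^{-1}\log Z_N(\beta)\to\beta^2/2\qquad\text{for all }0<\beta<\bs .
\end{equation}
This holds almost surely. For \eqref{RS}, use Theorem \ref{quoted}(b), Gaussian concentration and convexity in $\beta$. Constants $c,C>0$ may depend on $p$ and $\beta$, but not on $N$. We write $\nu(g)$ for $\int g\,d\nu$.

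Put $\Lambda_N(\beta)=-N^{-1}\log\lambda_N(\beta)$. Since $H$ is bounded, $\Lambda_N$ is Lipschitz in $\beta$, uniformly in $N$. Also $\Lambda_N(0)\to0$. Using the coordinates as test functions gives $\lambda_N\le(1-|\pi(\s)|^2)^{-1}$. The density of $\pi$ is at most $e^{CN}$, so $|\pi(\s)|\le1-c$. Thus
\begin{equation}\label{trivial}
\lambda_N\le C.
\end{equation}

Let $\psi$ satisfy $-L\psi=\lambda_N\psi$ and $\pi(\psi^2)=1$. Consider the probability measures
\[
\nu_1=\psi^2\,\pi,\qquad\nu_2=\frac{|\nabla\psi|^2}{N\lambda_N}\,\pi .
\]
The Rayleigh quotient of this fixed $\psi$ at inverse temperature $\beta'$ is at least $\lambda_N(\beta')$, with equality at $\beta'=\beta$. So the two have the same derivative at $\beta$ whenever $\lambda_N$ is differentiable there. Since $\pi(\psi)=0$, we obtain
\begin{equation}\label{HF}
\Lambda_N'(\beta)=\nu_1(H)-\nu_2(H).
\end{equation}

The integrated Bochner formula reads
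\[
N^2\pi\big((L\psi)^2\big)=\pi\big(\|\nabla^2\psi\|_{\mathrm{HS}}^2\big)+\pi\big((\mathrm{Ric}-N\beta\nabla^2H)(\nabla\psi,\nabla\psi)\big).
\]
Its left side is $N\lambda_N\pi(|\nabla\psi|^2)$. By \eqref{trivial}, $\mathrm{Ric}\geq0$ and Lemma \ref{hess}(a), it follows that $\pi(\|\nabla^2\psi\|_{\mathrm{HS}}^2)\le CN\pi(|\nabla\psi|^2)$. Hence both $\nu_1$ and $\nu_2$ have the form $u^2\pi$, with $u$ Lipschitz and
\begin{equation}\label{fisher}
\pi(|\nabla u|^2)\le CN .
\end{equation}
A change of order $N$ in $\log u$ over a distance of order one has squared gradient of order $N^2$. So \eqref{fisher} says that both measures are approximately stationary.

We now list the energies that such measures can have. Define
\[
\En(m)=\partial_\beta F(m),\qquad\varphi(q)=\frac q{1-q}-\beta^2pq^{p-1}.
\]
For $\beta<\bs$ we have $\varphi(0)=0$ and $\varphi'=(1-w^2)/(1-q)^2>0$. Euler's identity $m\cdot\nabla H(m)=pH(m)$ gives
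\begin{equation}\label{euler}
\beta p\,\big(\En(m)-\beta\big)=\varphi(|m|^2)+m\cdot\nabla F(m).
\end{equation}
For $\beta\geq\bB$, put $E_\pm=\beta+\varphi(q_\pm)/(\beta p)$, so that $\beta<E_-\le E_+$. The computation leading to \eqref{euler}, together with $f'(q_\pm)=0$, shows that $E_\pm=\partial_\beta f(q_\pm)$. Therefore
\begin{equation}\label{Dprime}
D'(\beta)=E_+-E_-,\qquad\bB<\beta<\bs .
\end{equation}
Let $I_\beta=\{\beta\}$ if $\beta<\bB$. If $\beta\geq\bB$, let
\[
I_\beta=\{\beta\}\cup[E_-,E_+],\qquad\Pa=\{\s\in\Sp:H(\s)\le(\beta+E_-)/2\}.
\]
The next two results are proved in Sections \ref{sec3} and \ref{sec4}.

\begin{prop}\label{stationary}
Let $0<\beta<\bs$. Let $u=u_N$ be Lipschitz functions on $\Sp$ with $\pi(u^2)=1$ and $\pi(|\nabla u|^2)=o(N^2)$, and let $\nu=u^2\pi$.
\begin{itemize}
\item[(a)] The distance from $H(\s)$ to $I_\beta$ tends to $0$ in $\nu$-probability.
\item[(b)] If $\beta\geq\bB$, $B_N\subset\Pa$ and $\pi(B_N)\le e^{-bN}$ for a fixed $b>0$, then $\nu(B_N)\to0$.
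\end{itemize}
\end{prop}

\begin{prop}\label{bottleneck}
If $\bB<\beta<\bs$, then $\liminf_N\Lambda_N(\beta)\geq D(\beta)$ a.s.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound on $\Lambda_N$ is given by \eqref{trivial} and Proposition \ref{bottleneck}. For the upper bound, take $\beta\neq\bB$ at which every $\Lambda_N$ is differentiable. If $\beta<\bB$, then $\Lambda_N'(\beta)\to0$ by \eqref{HF}, \eqref{fisher} and Proposition \ref{stationary}(a).

Let $\beta>\bB$, and put $\alpha_j=\nu_j(\Pa)$. By \eqref{RS} and the exponential Chebyshev inequality, $\pi(\Pa^c)\le e^{-4bN}$ for some $b>0$ and all large $N$. Let $t=e^{bN}$, and let $\theta$ be the truncation of $\psi$ at $\pm t$. Integrating the eigenvalue equation against $\theta$ gives
\[
\nu_2(|\psi|\le t)=\pi(\theta\psi)\le\alpha_1+t\,\pi(|\psi|\mathbf 1_{\Pa^c})\le\alpha_1+e^{-bN}.
\]
Since $\pi(|\psi|>t)\le e^{-2bN}$, Proposition \ref{stationary}(b) shows that $\nu_2(\Pa\cap\{|\psi|>t\})\to0$. Hence $\alpha_2\le\alpha_1+o(1)$. Proposition \ref{stationary}(a) now yields
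\[
\nu_1(H)\le\alpha_1\beta+(1-\alpha_1)E_++o(1),\qquad
\nu_2(H)\geq\alpha_1\beta+(1-\alpha_1)E_--o(1).
\]
By \eqref{HF} and \eqref{Dprime}, $\limsup_N\Lambda_N'(\beta)\le D'(\beta)$.

This inequality thus holds for almost every $\beta\in(0,\bs)$. The derivatives $\Lambda'_N$ are uniformly bounded, so integration and Fatou's lemma give $\limsup_N\Lambda_N(\beta)\le D(\beta)$.
\end{proof}

\section{Proof of Proposition \ref{stationary}}\label{sec3}

We sample $\s$ from $\nu$ and observe it through Gaussian noise. A precise observation $y$ determines a critical point of $F(m)+y\cdot m$. We then degrade the observation gradually and follow this critical point until $y=0$. The posterior distribution may split among exponentially many critical points, so we also keep a label that records which one is being followed. The main point is that this label is almost independent of the noise.

Below, $\tr$ is the trace divided by $N$, and $\hat y=y/|y|$. A Gaussian vector $g\sim\mathcal N(0,I/N)$ satisfies $\E[g\cdot Ag]=\tr A$.

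\paragraph{Step 1 -- The TAP Hessian.}
Let $\Omega$ be a closed ball centered at $0$, of radius less than $1$. By Lemma \ref{hess}(a), the derivatives of $F$ of any fixed order are bounded on $\Omega$ as multilinear forms. With $q=|m|^2$, set
\[
X(m)=-\nabla^2F(m)=a(q)I+2a'(q)\,mm^{\top}-\beta\nabla^2H(m).
\]
Fix $\bar w\in(\beta/\bs,1)$ and put $c_0=(1-\bar w)^2/2$. Let $P(m)$ be the spectral projection of $X(m)$ on $(-\infty,c_0)$. Let $\Gamma(m)=\chi(X(m))$, where $\chi$ is smooth and compactly supported, $\chi(x)=1/x$ on $[c_0,C]$, and $C$ exceeds the norm of $X$ on a neighborhood of $\Omega$.

\begin{lem}\label{resolvent}
There is a constant $K$ such that $P(m)$ has rank at most $K$ for all $m\in\Omega$ and all large $N$. Uniformly in $m\in\Omega$ and in unit vectors $v$, we have $\tr\Gamma=1-q+o(1)$ and
\begin{equation}\label{traces}
\begin{gathered}
\tr(\Gamma^2\nabla^2F)=-(1-q)+o(1),\qquad\tr(\Gamma^2\nabla^2\En)=o(1),\\
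\tr(\Gamma^2\nabla^2\partial_vF)=-2\,m\cdot v+o(1).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
By homogeneity and \eqref{wa}, $X(m)$ differs by a matrix of rank one from
\[
(1-q)^{-1}\big(1+w^2-wA(\hat m)\big),
\]
where $w=w(q)\le\bar w$ and $A$ is the matrix of Lemma \ref{hess}. Since $1+w^2-w(2+c_0)\geq c_0$, part (c) of that lemma bounds the rank of $P$. The integral of $(1+w^2-wx)^{-1}$ against the semicircle law equals $1$ for $0\le w<1$. So part (b) gives $\tr\Gamma=1-q+o(1)$. The first formula in \eqref{traces} follows, because $\Gamma^2X-\Gamma$ is bounded and has rank at most $K$.

The estimate $\tr\Gamma+|m|^2-1=o(1)$ is uniform for $(\beta,m)$ in a slightly larger set. Its left side has bounded second derivatives in $(\beta,m)$, as one sees by writing $\chi$ as a Fourier integral and using Duhamel's formula. Hence its first derivatives are $o(1)$. Any first derivative satisfies
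\[
\partial\tr\Gamma=\tr\big(\chi'(X)\,\partial X\big)=-\tr(\Gamma^2\,\partial X)+O(K/N).
\]
Taking $\partial=\partial_\beta$ and $\partial=\partial_v$ gives the other two formulas.
\end{proof}

For a small constant $\eta>0$, set $\rho=16\eta/c_0$ and
\[
\Cr(y)=\{m\in\Omega:|\nabla F(m)+y|<2\eta\}.
\]

\begin{lem}\label{finite}
If $\eta$ is small enough, then for every $y$, a $\rho$-separated subset of $\Cr(y)$ has at most $13^K$ points in any ball of radius $3\rho$.
\end{lem}

\begin{proof}
Let $X$ and $P$ be evaluated at one of these points, and let $d$ be the difference of any two of them. The gradients of $F$ at these two points differ by at most $4\eta\le c_0|d|/4$. Thus $|Xd|\le c_0|d|/4+C\rho|d|\le c_0|d|/2$. Since $|Xd|\geq c_0|d-Pd|$, we get $|Pd|\geq|d|/2$. The images of the points under $P$ are therefore $\rho/2$-separated, and lie in a ball of radius $3\rho$ in dimension at most $K$. A volume comparison concludes the proof.
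\end{proof}

\paragraph{Step 2 -- Strong external fields.}
Fix a large constant $S$, and let $|y|\geq S/4$. A critical point of $F(m)+y\cdot m$ solves $a(q)m=y+\beta\nabla H(m)$, so it lies within $C/|y|$ of $\hat y$. On that part of the open unit ball, $X\geq I$ if $S$ is large. Hence there is a unique critical point $M(y)$, and it is the maximizer. The value $\Phi(y)=F(M(y))+y\cdot M(y)$ is smooth, and
\[
\nabla\Phi=M,\qquad\nabla^2\Phi=X(M)^{-1}\le I,\qquad\partial_\beta\Phi=\En(M).
\]
Define also
\[
\Phi_N(y)=\frac1N\log\int e^{N(\beta H(\s)+y\cdot\s)}d\s,\qquad\pi_y(d\s)\propto e^{Ny\cdot\s}\pi(d\s).
\]
For $S$ large, the cap $\mathcal K_y=\{\s\cdot\hat y\geq1/2\}$ satisfies $\pi_y(\mathcal K_y^c)\le e^{-N}$. Moreover, the spherical Hessian of $\beta H(\s)+y\cdot\s$ is at most $-I$ on $\mathcal K_y$.

\begin{lem}\label{strong}
Uniformly in $S/2\le|y|\le2S$,
\[
\Phi_N(y)=\Phi(y)+o(1),\qquad|\pi_y(\s)-M(y)|=o(1),\qquad\pi_y(H)=\En(M(y))+o(1).
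\]
\end{lem}

\begin{proof}
Fix $S'>4S$ and work on the annulus $S/4\le|y|\le S'$. There
\[
N^{-1}\Delta\Phi_N+|\nabla\Phi_N|^2=1,\qquad N^{-1}\Delta\Phi+|\nabla\Phi|^2=1+o(1).
\]
The first identity holds because $|\s|=1$. The second is Lemma \ref{resolvent}, applied to a ball containing the points $M(y)$. So $W=\Phi_N-\Phi$ satisfies
\[
N^{-1}\Delta W+\mathbf b\cdot\nabla W=o(1),\qquad\mathbf b=\pi_y(\s)+M(y),\qquad\mathbf b\cdot\hat y\geq1 .
\]
By Laplace's method and the Lipschitz bound on $H$, both $\Phi_N(y)$ and $\Phi(y)$ equal
\[
\beta H(\hat y)+\max_q\big\{|y|\sqrt q+\tfrac12\log(1-q)\big\}+O(|y|^{-1/2})+o(1).
\]
Let $\delta_N\to0$ dominate the $o(1)$ terms, and put
\[
U(y)=Ce^{-\sqrt N(|y|-S/4)}+\delta_N(S'+1-|y|)+C/\sqrt{S'} .
\]
Then $|W|\le U$ on the boundary of the annulus, and $N^{-1}\Delta U+\mathbf b\cdot\nabla U\le-\delta_N$ inside. The maximum principle gives $|W|\le U$. Letting $N\to\infty$ and then $S'\to\infty$, we get $W\to0$ uniformly on $S/3\le|y|\le3S$.

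The convergence is also locally uniform in $\beta$. The function $\Phi_N$ is convex in $(\beta,y)$, and $\Phi$ has bounded second derivatives. So the difference of their gradients in $(\beta,y)$ tends to $0$, which gives the other two claims.
\end{proof}

From now on $\Omega=\{|m|^2\le1-1/(4S)\}$. This ball contains $M(y)$ for $S/2\le|y|\le2S$.

Let $n$ be a large integer and $h=S/n$. Constants will not depend on $h$, and $o(1)$ refers to $N\to\infty$ with $h$ fixed. Choose a smooth partition of unity $\sum_k\chi_k^2=1$ on the range of $H$, with $O(h^{-1/2})$ terms, each supported in an interval of length $\sqrt h$. The terms with $\nu(\chi_k(H)^2)<h$ carry total mass $O(\sqrt h)$, and we discard them. For each other term, the function $\chi_k(H)u$, once normalized, again satisfies the hypotheses of the proposition. Until the last paragraph of Step 5 we work with one such piece. That is, we assume that for some number $E$,
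\begin{equation}\label{window}
|H-E|\le\sqrt h\qquad\nu\text{-a.s.}
\end{equation}

Let $\s\sim\nu$, let $B$ be an independent Brownian motion in $\R^N$, and put
\[
Y_t=t\s+N^{-1/2}B_t,\qquad y_i=Y_{ih},\qquad g_i=h^{-1/2}(y_{i+1}-y_i-h\s).
\]
We use $\PP$ and $\E$ for this randomness only. Let $\gamma=\mathcal N(0,SI/N)$. By Bayes' formula, $y_n$ has law $\varrho\,Q$, where
\begin{equation}\label{Q}
\varrho(y)=\pi_y(u^2),\qquad Q(dy)=Z_N^{-1}e^{N(\Phi_N(y)-S/2)}\gamma(dy).
\end{equation}
Given $y_n=y$, the law of $\s$ is $\nu_y=u^2\pi_y/\varrho(y)$. Furthermore,
\[
\E\big[\pi_{y_n}(|\nabla u|^2)/\varrho(y_n)\big]=\pi(|\nabla u|^2)=o(N^2).
\]
So there is a set $\mathcal G\subset\{S/2\le|y|\le2S\}$ with $\PP(y_n\in\mathcal G)\to1$, on which $\nu_y(\mathcal K_y)=1-o(1)$ and $\pi_y(|\nabla u|^2)/\varrho(y)=o(N^2)$, uniformly.

For $y\in\mathcal G$, condition $\nu_y$ and $\pi_y$ on $\mathcal K_y$ and apply Theorem \ref{quoted}(c). The conditioned measures have relative entropy $o(N)$ and Wasserstein distance $o(1)$. With Lemma \ref{strong} and \eqref{window}, this shows that on $\{y_n\in\mathcal G\}$,
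\begin{equation}\label{terminal}
\E[\s\mid y_n]=M(y_n)+o(1),\qquad\En(M(y_n))=E+O(\sqrt h).
\end{equation}
The entropy bound and Markov's inequality also give
\begin{equation}\label{fine}
\PP\big(u(\s)^2>e^{\delta N}\varrho(y_n)\big)\to0\qquad\text{for every }\delta>0.
\end{equation}

\paragraph{Step 3 -- Labels.}
We define labels $\ell_i$ for $i=n,n-1,\ldots,0$, and write $\zeta_i=(y_i,\ell_i)$. One possible label is a cemetery state $\dagger$, and we call $\zeta_i$ \emph{alive} if $\ell_i\neq\dagger$. To each alive $\zeta_i$ we attach a point $m_i\in\Omega$, which is a function of $\zeta_i$ and satisfies
\begin{equation}\label{hyp}
|G_i|<\eta,\qquad\text{where }G_i=\nabla F(m_i)+y_i .
\end{equation}
Set $\ell_n=\dagger$ if $y_n\notin\mathcal G$. Otherwise give $\ell_n$ a fixed second value and put $m_n=M(y_n)$, so that $G_n=0$.

For each $y$, choose a maximal $\rho$-separated subset $\mathcal M(y)$ of $\Cr(y)$. This and the other choices below can be made measurably. Suppose that the construction has reached level $i+1$. We first define a provisional label $\ell_i^0$.

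If $\ell_{i+1}=\dagger$ or $|y_{i+1}-y_i|\geq\eta$, set $\ell_i^0=\dagger$. Otherwise $m_{i+1}\in\Cr(y_i)$, and we let $x$ be the point of $\mathcal M(y_i)$ nearest to $m_{i+1}$. Apply Lemma \ref{pin}, with $\delta=h^2$, to the conditional law of $m_{i+1}$ given $(y_i,x)$. Let $k\le k_0(h)$ be the index of the cell containing $m_{i+1}$. Set
\[
\ell_i^0=(x,k),\qquad m_i=\E[m_{i+1}\mid y_i,\ell_i^0].
\]
Both $m_i$ and $m_{i+1}$ lie within $\rho$ of $x$. Hence
\begin{equation}\label{apriori}
|m_{i+1}-m_i|\le2\rho,\qquad|G_i|\le C\eta .
\end{equation}

\begin{lem}\label{indep}
The mutual information between $g_i$ and $(y_i,\ell_i^0)$ is $o(N)$.
\end{lem}

\begin{proof}
The vector $g_i$ is independent of $(\s,y_i)$. So the mutual information is at most the conditional entropy of $\ell_i^0$ given $(\s,y_i)$. Fix $(\s,y_i)$. Then $\ell_i^0$ is a function of the Gaussian vector $(g_i,\ldots,g_{n-1})$, and it takes at most $e^{CN}$ values for large $N$. By Lemma \ref{iso}, it suffices to bound, independently of $N$, the number of its values on a ball of radius $\eta/(2\sqrt S)$.

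Consider the points of such a ball at which $\ell_i^0\neq\dagger$. Fix one of them, with path $(\bar y_j)$. The path of any other one stays within $\eta$ of $(\bar y_j)$. By \eqref{hyp} and \eqref{apriori} at the levels above $i$, its points $m_j$ satisfy
\[
|m_n-M(\bar y_n)|\le\rho,\qquad m_j\in\Cr(\bar y_j),\qquad|m_j-m_{j+1}|\le2\rho\qquad(i<j<n).
\]
If $r$ balls of radius $\rho$ cover the possible values of $m_{j+1}$, then by Lemma \ref{finite}, $13^Kr$ such balls cover the possible values of $m_j$. So $13^{Kn}$ balls of radius $\rho$ cover the possible values of $m_{i+1}$. One more use of Lemma \ref{finite} leaves at most $13^{K(n+1)}$ choices for $x\in\mathcal M(y_i)$, and there are at most $k_0$ choices for $k$.
\end{proof}

We now set $\ell_i=\ell_i^0$ if, conditionally on $(y_i,\ell_i^0)$, both
\begin{equation}\label{tests}
\|\operatorname{Cov}(m_{i+1})\|_{\mathrm{op}}\le h^2\quad\text{and}\quad\KL\big(\mathrm{law}(g_i)\,\big|\,\mathcal N(0,I/N)\big)\le\delta_NN .
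\end{equation}
Otherwise we set $\ell_i=\dagger$. Here $\delta_N\to0$ slowly enough that, by Lemma \ref{indep}, the second condition fails with probability $o(1)$. If $h+2\sqrt h<\eta$, then each level kills with probability at most $h^2+o(1)$. We shall verify \eqref{hyp} at level $i$ in Step 4. The construction then reaches level $0$, and
\begin{equation}\label{alive}
\PP(\zeta_0\text{ is alive})\geq1-Sh-o(1).
\end{equation}

Given $(\s,y_{i+1},\ldots,y_n)$, the law of $y_i$ is that of a Brownian bridge, and it depends only on $y_{i+1}$. Also $\zeta_i$ is a function of $(y_i,\zeta_{i+1})$. So $\s,\zeta_n,\zeta_{n-1},\ldots,\zeta_0$ is a Markov chain. In particular, for alive $\zeta_i$, \eqref{terminal} gives
\begin{equation}\label{bary}
m_i=\E[m_n\mid\zeta_i]=\E[\s\mid\zeta_i]+o(1).
\end{equation}

\paragraph{Step 4 -- Propagation of the TAP equation.}
Condition on an alive value of $\zeta_i$, and write $\E_i$ for the conditional expectation. The constants in this step do not depend on $\eta$, and all errors are uniform in $\zeta_i$. Let $X,P,\Gamma$ be evaluated at $m_i$, and put $d=m_{i+1}-m_i$, so that $\E_id=0$.

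By \eqref{tests} and Theorem \ref{quoted}(c), we can couple $g_i$ with a vector $g\sim\mathcal N(0,I/N)$ so that $\E_i|g_i-g|^2=o(1)$. Define
\[
e=d-\sqrt h\,\Gamma g,\qquad\eps_i^2=\E_i|e|^2,\qquad R_i=h^{3/2}+\sqrt h\,\eps_i+\eps_i^2 .
\]
We have $|d|\le2\rho$ and $|d|^2\le2|e|^2+2h|\Gamma g|^2$. Multiplying the latter by $|d|^{k-2}$ and using Young's inequality gives
\begin{equation}\label{moments}
\E_i|d|^k\le C\big(h^{k/2}+\rho^{k-2}\eps_i^2\big),\qquad k=3,4.
\end{equation}
So for any function $\Theta$ on $\Omega$ with bounded second and third derivatives, Taylor's formula yields
\begin{equation}\label{ito}
\E_i\Theta(m_{i+1})-\Theta(m_i)=\frac h2\tr\big(\Gamma^2\nabla^2\Theta(m_i)\big)+O(R_i).
\end{equation}

Take $\Theta=\partial_vF$. By \eqref{traces}, the mean increment of $\nabla F(m_i)$ is $-hm_i+O(R_i)$. By \eqref{bary}, $\E_i[y_{i+1}-y_i]=hm_i+o(1)$. The leading terms cancel, and we get
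\begin{equation}\label{drift}
|\E_i[G_{i+1}-G_i]|\le CR_i .
\end{equation}

Expanding instead to first order,
\[
G_{i+1}-G_i=-Xe+\sqrt h\,(I-X\Gamma)g+\sqrt h\,(g_i-g)+O(h+|d|^2).
\]
The second and third terms are $o(1)$ in $L^2$; for the second, note that $I-X\Gamma$ is bounded and has rank at most $K$. By \eqref{moments}, the last term has $L^2$ norm at most $C(h+\rho\eps_i)$. Finally, $|Xe|\geq c_0(|e|-|Pe|)$, and the first condition in \eqref{tests} gives $\E_i|Pe|^2\le2Kh^2+o(1)$. For $\eta$ small enough, we conclude that
\begin{equation}\label{variance}
\E_i|G_{i+1}-G_i|^2\geq\frac{c_0^2}4\eps_i^2-Ch^2 .
\end{equation}

By \eqref{drift} and \eqref{variance},
\[
\E_i|G_{i+1}|^2\geq|G_i|^2-C|G_i|R_i+\frac{c_0^2}4\eps_i^2-Ch^2 .
\]
Since $|G_i|\le C\eta$ by \eqref{apriori}, for small $\eta$ we have
\[
C|G_i|R_i\le\frac{c_0^2}8\eps_i^2+Ch|G_i|^2+Ch^2.
\]
We now fix $\eta$. It follows that
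\begin{equation}\label{gronwall}
(1-Ch)|G_i|^2+\frac{c_0^2}8\eps_i^2\le\E_i|G_{i+1}|^2+Ch^2 .
\end{equation}
Starting from $G_n=0$, this gives $|G_i|^2\le C'h$ for every alive $\zeta_i$, with $C'$ independent of $i$ and $h$. For small $h$, this proves \eqref{hyp} at level $i$ and completes the construction.

Given an alive $\zeta_0$, all the $\zeta_i$ are alive. By the Markov property we may sum \eqref{gronwall} over $i$, which gives $\sum_i\E[\eps_i^2\mid\zeta_0]\le Ch$. Since $y_0=0$, we arrive at
\begin{equation}\label{summary}
|\nabla F(m_0)|\le C\sqrt h,\qquad\sum_{i<n}\E[R_i\mid\zeta_0]\le C\sqrt h .
\end{equation}

\paragraph{Step 5 -- Energy and entropy.}
Apply \eqref{ito} to $\Theta=\En$ and $\Theta=F$, and sum over $i$. By \eqref{traces}, \eqref{terminal} and \eqref{summary}, for alive $\zeta_0$,
\begin{align}
\En(m_0)&=E+O(\sqrt h),\label{energy}\\
\E[F(m_n)\mid\zeta_0]&=F(m_0)-\frac S2+\frac h2\sum_{i<n}\E\big[|m_i|^2\mid\zeta_0\big]+O(\sqrt h).\label{free}
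\end{align}

Since $a\geq1$, we have $|\nabla F(m)|\geq|m|-C|m|^{p-1}$. So \eqref{summary} leaves two cases.
\begin{itemize}
\item[(i)] $|m_0|\le C\sqrt h$. Then $E=\beta+O(\sqrt h)$ and $F(m_0)=\beta^2/2+O(h)$.
\item[(ii)] $q=|m_0|^2\geq c$. By \eqref{GS},
\[
-C\sqrt h\le m_0\cdot\nabla F(m_0)=\beta pH(m_0)-a(q)q\le2qf'(q)+o(1).
\]
For small $h$ this is impossible if $\beta<\bB$. If $\beta\geq\bB$, it forces the distance from $q$ to $[q_-,q_+]$ to vanish as $h\to0$. By \eqref{euler}, \eqref{energy} and the monotonicity of $\varphi$, the same is true of the distance from $E$ to $[E_-,E_+]$.
\end{itemize}
Alive values of $\zeta_0$ exist by \eqref{alive}. So there is a function $\omega$, with $\omega(h)\to0$ as $h\to0$, such that
\begin{equation}\label{conclA}
\operatorname{dist}(E,I_\beta)\le\omega(h)\qquad\text{for all large }N.
\end{equation}

Suppose now that $\beta\geq\bB$ and $\nu(\Pa)>0$. For small $h$, every alive $\zeta_0$ is then in case (i). Put
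\[
V=\frac h2\sum_{i<n}\E\big[|m_i|^2;\,\zeta_0\text{ alive}\big].
\]
By Lemma \ref{strong}, \eqref{terminal} and the identity $\E[y_n\cdot\s]=S$,
\[
\E\Phi_N(y_n)=\E[F(m_n);\,y_n\in\mathcal G]+S+o(1).
\]
Together with \eqref{alive} and \eqref{free}, this gives
\begin{equation}\label{phi}
\E\Phi_N(y_n)=\frac{\beta^2}2+\frac S2+V+O(\sqrt h).
\end{equation}
In its own filtration, $Y_t$ has drift $\E[\s\mid Y_t]$. This drift is a martingale, so its second moment increases with $t$. Girsanov's theorem, Jensen's inequality, \eqref{alive} and \eqref{bary} give
\begin{equation}\label{girsanov}
\frac1N\KL(\varrho Q\,|\,\gamma)\le\frac12\int_0^S\E\big|\E[\s\mid Y_t]\big|^2dt\le\frac h2\sum_{i=1}^n\E\big|\E[\s\mid\zeta_i]\big|^2\le V+Ch .
\end{equation}
Combining \eqref{Q}, \eqref{RS}, \eqref{phi} and \eqref{girsanov}, we obtain
\[
\frac1N\E\log\varrho(y_n)=\frac1N\KL(\varrho Q\,|\,\gamma)-\E\Phi_N(y_n)+\frac S2+\frac1N\log Z_N\le C\sqrt h .
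\]
The negative part of $\log\varrho(y_n)$ has mean at most $1$. By Markov's inequality and \eqref{fine}, $\nu(u^2>e^{2h^{1/4}N})\le Ch^{1/4}$ for large $N$. Hence
\begin{equation}\label{conclB}
\nu(B_N)\le Ch^{1/4}+e^{(2h^{1/4}-b)N}.
\end{equation}

The original measure $\nu$ is a mixture of pieces satisfying \eqref{window}, up to a discarded mass $O(\sqrt h)$. Each piece obeys \eqref{conclA}. In the setting of (b), each piece also obeys \eqref{conclB}, trivially so if it gives no mass to $\Pa$. Letting $N\to\infty$ and then $h\to0$ proves both parts of the proposition.\qed

\section{Proof of Proposition \ref{bottleneck}}\label{sec4}

In this section $\PP$ and $\E$ refer to the disorder. For $x\in\Sp$ and $q\in\{0,q_-,q_+\}$, let
\[
Z(x,q)=(1-q)^{N/2}\int e^{N\beta H(\sqrt q\,x+\sqrt{1-q}\,\tau)}d\tau,
\]
where $\tau$ is uniform on the unit sphere of $x^\perp$.

Condition on $H(x)=E$ and on the spherical gradient of $H$ vanishing at $x$. Then $H(\sqrt q\,x+\sqrt{1-q}\,\tau)-Eq^{p/2}$ is a centered Gaussian field with covariance $N^{-1}\xi_q(\tau\cdot\tau')$, where
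\[
\xi_q(r)=\big(q+(1-q)r\big)^p-q^p-pq^{p-1}(1-q)r .
\]
We have $\beta^2\xi_q''(r)(1-r)^2=w(q+(1-q)r)^2<1$, so Theorem \ref{quoted}(b) applies.

Fix $\eps>0$. Call $x$ \emph{bad} if $|N^{-1}\log Z(x,q)-f(q)|>\eps$ for one of the three values of $q$. By Gaussian concentration, the conditional probability that $x$ is bad is at most $e^{-c(\eps)N}$ whenever $\beta|E-E_0|\le\eps/2$ and $N$ is large.

Under the same conditioning, the spherical Hessian at $x$ has the law of $\mathsf M=\sqrt{p(p-1)}\,\mathsf A-pE\,I$. Here $\mathsf A$ is a GOE matrix of size $N-1$ with off-diagonal variance $1/N$. For $E$ near $E_0$ we have $pE>2\sqrt{p(p-1)}$, and therefore
\[
\big(\E\det\mathsf M^2\big)^{1/2}\le e^{o(N)}\,\E|\det\mathsf M| .
\]
Indeed, both sides equal the exponential of $N$ times the semicircle average of $\log(pE-\sqrt{p(p-1)}\,t)$, up to factors $e^{o(N)}$. For the upper bound, truncate the logarithm from below and use Gaussian concentration. For the lower bound, restrict to the event that the spectrum of $\mathsf A$ is typical.

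Now apply the Kac--Rice formula and the Cauchy--Schwarz inequality. For small $\delta$, the mean number of bad critical points with $|H-E_0|\le\delta$ is at most $e^{-c(\eps)N/2+o(N)}$ times the mean number of all critical points with $|H-E_0|\le\delta$. By Theorem \ref{quoted}(a), this product is summable in $N$ if $\delta$ is small enough. Let $x$ be a maximizer of $H$ on $\Sp$. By \eqref{GS} and the Borel--Cantelli lemma, almost surely $x$ is not bad for large $N$.

Consider the slabs $\mathcal B_q=\{\sqrt q\le\s\cdot x\le\sqrt q+1/N\}$. Since $H$ is Lipschitz, we have $Z_N\pi(\mathcal B_q)=e^{o(N)}Z(x,q)$. As $\eps$ is arbitrary and $f(0)=\beta^2/2$, \eqref{RS} gives, almost surely,
\[
\pi(\mathcal B_q)=e^{N(f(q)-f(0))+o(N)},\qquad q\in\{0,q_-,q_+\}.
\]
The test function $\min\{1,N(\s\cdot x-\sqrt{q_-})^+\}$ equals $0$ on $\mathcal B_0$ and $1$ on $\mathcal B_{q_+}$. Its gradient has norm at most $N$ and is supported in $\mathcal B_{q_-}$. Therefore
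\[
\lambda_N\le\frac{N\,\pi(\mathcal B_{q_-})}{\pi(\mathcal B_0)\,\pi(\mathcal B_{q_+})}=e^{-ND(\beta)+o(N)} .
\]
This proves the proposition.\qed

\appendix
\section{Appendix}

\begin{lem}\label{hess}
For $x\in\Sp$, let $A(x)=\nabla^2H(x)/\sqrt{p(p-1)}$, where $\nabla^2$ is the Euclidean Hessian. The following hold almost surely.
\begin{itemize}
\item[(a)] For large $N$, $H$ and all its derivatives are bounded on the unit ball, as multilinear forms, by a constant depending only on $p$.
\item[(b)] The empirical spectral measure of $A(x)$ converges to the semicircle law on $[-2,2]$, uniformly in $x\in\Sp$.
\item[(c)] For each $\eps>0$ there is a $K$ such that, for large $N$, no $A(x)$ has more than $K$ eigenvalues above $2+\eps$.
\end{itemize}
\end{lem}

\begin{proof}
A union bound over nets shows that the injective norm of the tensor $J$ is at most $C\sqrt N$, except with probability $e^{-N}$. This gives (a). In particular $x\mapsto A(x)$ is Lipschitz in operator norm, so it suffices to prove (b) and (c) on a fine net of $\Sp$, with $e^{O(N)}$ points.

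For fixed $x$, the compression of $A(x)$ to $x^\perp$ is a GOE matrix with off-diagonal variance $1/N$. By interlacing, we may replace $A(x)$ by this compression. The normalized trace of a Lipschitz function of it deviates from its mean by $\eps$ with probability at most $2e^{-c\eps^2N^2}$. This gives (b). The sum of its $K$ largest eigenvalues has mean at most $K(2+o(1))$, and is a $\sqrt{2K/N}$-Lipschitz function of standard Gaussian variables. So it exceeds $K(2+\eps/2)$ with probability at most $e^{-c\eps^2KN}$. For large $K$ this beats the size of the net, which gives (c).
\end{proof}

\begin{lem}\label{pin}
For each $\delta>0$ there is a $k_0$, independent of $N$, with the following property. For any probability measure on the unit ball of $\R^N$, there is a partition into at most $k_0$ cells such that the cells whose conditional covariance has operator norm above $\delta$ have total mass at most $\delta$.
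\end{lem}

\begin{proof}
Start from the trivial partition. If the condition fails, cut each offending cell into slabs of width $\sqrt\delta$, perpendicular to the top eigenvector of its covariance. In each slab, the variance in that direction is at most $\delta/4$. So the mean of the total conditional variance decreases by at least $3\delta^2/4$. It is initially at most $1$, so the procedure stops after at most $2\delta^{-2}$ rounds.
\end{proof}

\begin{lem}\label{iso}
Let $g\sim\mathcal N(0,I/N)$ in any dimension. Suppose that a measurable function $\ell$ takes at most $e^{CN}$ values, and at most $k$ values on each ball of radius $r$. Then the Shannon entropy of $\ell(g)$ is $O(\sqrt N)$, with a constant depending only on $C$, $k$ and $r$.
\end{lem}

\begin{proof}
Let $\Psi$ be the standard Gaussian tail function and $t=N^{1/4}$. For large $N$ we have $t<r\sqrt N$. Consider a level set of $\ell$ with probability $\Psi(s)$, where $s\geq t$. By Gaussian isoperimetry and the log-concavity of $\Psi$, its $r$-neighborhood has probability at least $\Psi(s-t)\geq\Psi(s)/(2\Psi(t))$. Each point lies in at most $k$ of these neighborhoods. So such level sets have total probability at most $2k\Psi(t)$. There are at most $1/\Psi(t)$ other level sets. The entropy is thus at most $\log2-\log\Psi(t)+2k\Psi(t)CN=O(\sqrt N)$.
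\end{proof}

\begin{teo}[Quoted results]\label{quoted}
\leavevmode
\begin{itemize}
\item[(a)] \emph{(Complexity, \cite{ABC}.)} For each $\eps>0$ there is a $\delta>0$ such that, for large $N$, the mean number of critical points of $H$ on $\Sp$ with $H\geq E_0-\delta$ is at most $e^{\eps N}$.
\item[(b)] \emph{(Replica symmetry, \cite{Tal06,Chen}.)} Let $\xi$ be a polynomial with nonnegative coefficients and $\xi(0)=\xi'(0)=0$. Let $H_\xi$ be the centered Gaussian field on $\Sp$ with covariance $N^{-1}\xi(\s\cdot\s')$. If $\beta^2\xi(r)+\log(1-r)+r\le0$ on $[0,1)$, then $N^{-1}\E\log\int e^{N\beta H_\xi}d\s\to\beta^2\xi(1)/2$. In particular, this holds if $\beta^2\xi''(r)(1-r)^2\le1$ on $[0,1)$.
\item[(c)] \emph{(Logarithmic Sobolev and transport inequalities, \cite{BGL,Wang}.)} Let $\mu\propto e^{-U}$ be a probability measure on Euclidean space or on a convex spherical cap, with $\nabla^2U\geq NI$. If $\mu(u^2)=1$, then
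\[
\frac N2\,W_2(u^2\mu,\mu)^2\le\KL(u^2\mu\,|\,\mu)\le\frac2N\,\mu(|\nabla u|^2).
\]
\end{itemize}
\end{teo}

\end{document}
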